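\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\def\Cset{\mathbb{C}}
\def\Nset{\mathbb{N}}
\def\Qset{\mathbb{Q}}
\def\Rset{\mathbb{R}}
\def\Zset{\mathbb{Z}}
\def\Fset{\mathbb{F}}
\def\m{\mathfrak{m}}
\def\q{\mathfrak{q}}
\def\f{\mathfrak{f}}
\def\M{\mathcal{M}}
\def\O{\mathcal{O}}
\def\d{\mathrm{d}}
\def\D{\mathrm{D}}
\def\hgt{\operatorname{ht}}
\def\ad{\operatorname{ad}}
\def\epsilon{\varepsilon}

\begin{document}

\title[Nonintegrability near multiply resonant equilibria]{Formal nonintegrability of Hamiltonian systems near multiply resonant equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Hamiltonian system with $n$ degrees of freedom and $q\ge1$ independent resonances at an equilibrium has $n-q+1$ classical formal first integrals: the energy and the integrals of Birkhoff and Gustavson. We prove that for $q\ge2$ there are in general no others, and that every formal meromorphic commutative vector field is a combination of their Hamiltonian vector fields. This holds for every $n$ and every quadratic part, outside a set of Hamiltonians of infinite codimension. When the quadratic part is semisimple, almost every Taylor polynomial of a fixed finite degree already forces the same conclusion. Thus two resonances are the exact threshold for generic formal nonintegrability, in the senses of both Liouville and Bogoyavlenskij. The proofs use a dimension count for differential operators and the monodromy of two model systems.
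\end{abstract}

\maketitle

\section{Introduction}

We are concerned with Hamiltonian systems
\begin{equation}
\dot z=X_H(z),\quad
X_H=\sum_{j=1}^n\Bigl(\frac{\partial H}{\partial y_j}\frac{\partial}{\partial x_j}
-\frac{\partial H}{\partial x_j}\frac{\partial}{\partial y_j}\Bigr),\quad
z=(x,y)\in\Cset^{2n},
\label{eqn:sys}
\end{equation}
near an equilibrium at the origin. Here $H=H_2+H_3+\cdots$ belongs to the ring $R=\Cset[[z]]$, and may in particular be real or convergent. We write $\m$ for the maximal ideal of $R$, $K$ for its field of fractions, and $\omega$ for the symplectic form.

\begin{dfn}[Bogoyavlenskij \cite{Bo98}]
\label{dfn:int}
The system \eqref{eqn:sys} is \emph{integrable over $K$} if, for some $r$, there are pairwise commuting, $K$-linearly independent vector fields $X_1=X_H,\dots,X_r$ with coefficients in $K$ that have $2n-r$ common first integrals in $K$ with independent differentials.
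\end{dfn}

Analytic or meromorphic integrability near the origin, real or complex, in the sense of Liouville or of Bogoyavlenskij, implies integrability over $K$.

Let $\pm\lambda_1,\dots,\pm\lambda_n$ be the eigenvalues of $X_{H_2}$. The \emph{resonance lattice} and \emph{resonance degree} are
\[
\Lambda=\{k\in\Zset^n\mid k\cdot\lambda=0\},\qquad q=\operatorname{rank}\Lambda,
\]
and we put $\ell=n-q$. In suitable linear symplectic coordinates the semisimple part of $H_2$ is $S=\sum\lambda_jI_j$, where $I_j=x_jy_j$. A monomial $x^\alpha y^\beta$ is \emph{resonant} if $\alpha-\beta\in\Lambda$. A formal symplectic transformation brings $H$ to \emph{Birkhoff normal form}, in which only resonant monomials occur. Let $\rho^1,\dots,\rho^\ell\in\Zset^n$ be a basis of $\Lambda^\perp$. In the normalizing coordinates,
\[
J_i=\sum_{j=1}^n\rho^i_jI_j,\quad i=1,\dots,\ell,
\]
are first integrals \cite{G66}. Together with $H$, they are the classical formal integrals of \eqref{eqn:sys}.

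\begin{dfn}
\label{dfn:max}
We call $H$ \emph{maximally nonintegrable} if
\begin{enumerate}
\item[\rm(i)] every vector field with coefficients in $K$ that commutes with $X_H$ is a $K$-linear combination of $X_{J_1},\dots,X_{J_\ell},X_H$;
\item[\rm(ii)] every first integral in $R$ is a formal power series in $J_1,\dots,J_\ell,H$.
\end{enumerate}
\end{dfn}

Applying (i) to $X_F$, we see that every first integral $F\in K$ is then functionally dependent on $J_1,\dots,J_\ell,H$. In Definition~\ref{dfn:int} both $r$ and $2n-r$ would be at most $n-q+1$. So a maximally nonintegrable Hamiltonian with $q\ge2$ is not integrable over $K$.

We have two main results. The first allows any quadratic part, with zero eigenvalues or Jordan blocks, and any prescribed finite jet.

\begin{thm}
\label{thm:main1}
Let $q\ge2$. Suppose that, for some $m\ge2$, the Taylor coefficients of $H$ of degree greater than $m$ are algebraically independent over the field generated by those of degree at most $m$. Then $H$ is maximally nonintegrable.
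\end{thm}

The second shows that in the semisimple case, which includes all linearly stable equilibria, a finite jet suffices.

\begin{thm}
\label{thm:main2}
For every resonance lattice $\Lambda$ of rank $q\ge2$ there is an integer $N=N(\Lambda)$ with the following property. Suppose that $H_2$ is semisimple with resonance lattice $\Lambda$, and that one of the following conditions holds$\,:$
\begin{enumerate}
\item[\rm(a)] the coefficients of $H_3,\dots,H_N$ are algebraically independent over the field generated by those of $H_2$;
\item[\rm(b)] the coefficients of the resonant monomials of degrees $3,\dots,N$ in a Birkhoff normal form of $H$ are algebraically independent over $\Qset$.
\end{enumerate}
Then $H$ is maximally nonintegrable, whatever its terms of degree greater than $N$ are.
\end{thm}

Condition (a) excludes only countably many hypersurfaces, so it holds for Lebesgue almost all real or complex $H_3,\dots,H_N$. The set excluded in Theorem~\ref{thm:main1} has infinite codimension, in the following sense.

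\begin{cor}
\label{cor:fam}
Let $H^\nu\in\m^2$, $\nu\in\Rset^s$, be real Hamiltonians whose Taylor coefficients are $C^1$ in $\nu$. Fix $m\ge2$ and let $A=\sum_{|\alpha|>m}a_\alpha z^\alpha$, where the $a_\alpha$ are independent random variables, uniformly distributed in arbitrary intervals of positive length. Then, almost surely, \emph{every} member $H^\nu+A$ of resonance degree at least two is maximally nonintegrable.
\end{cor}

The condition $q\ge2$ is sharp. If $q\le1$, every normal form is Liouville integrable: for $q=1$ one adds $H$ to $J_1,\dots,J_{n-1}$, or a suitable $I_j$ if $H$ depends on them. Since a finite jet can be normalized by an analytic transformation, it then has an analytically integrable extension. (See \cite{T26} for a global version in the nonresonant case.) Hence, \emph{for semisimple $H_2$, some finite jet forces analytic nonintegrability if and only if $q\ge2$.}

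Let us place these results among earlier ones. Yagasaki \cite{Y22} proved that general vector fields are analytically nonintegrable near fold-Hopf and double-Hopf equilibria, under conditions on a finite jet; see also \cite{Y23}. These equilibria are the simplest non-Hamiltonian ones of resonance degree two, and the present paper addresses the corresponding Hamiltonian question in all dimensions. The divergence results of Siegel \cite{S41}, P\'erez-Marco \cite{P03} and Krikorian \cite{K22} concern the convergence of formal integrals or normal forms, and do not limit the number of formal integrals. That additional formal integrals can fail to exist was shown by Duistermaat \cite{D84} for the $1{:}1{:}2$ resonance, and Zung \cite{Z05} points to this example for the failure of formal integrability when $q\ge2$. Further low-order resonances in three degrees of freedom were treated by Hoveijn and Verhulst \cite{HV90}, Christov \cite{C12,C18} and Yamanaka \cite{Ya19}; see the surveys \cite{V15,VB24}. These works analyze particular truncated normal forms, by numerical, Melnikov or Galoisian methods. We know of no earlier result that covers all resonances, or that determines all formal integrals for arbitrary $n$ and $q$.

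Our theorems have limits. They do not decide the integrability of a given Hamiltonian with rational coefficients. We do not compute $N(\Lambda)$, and we leave open whether Theorem~\ref{thm:main2} holds for nonsemisimple $H_2$.

The paper is organized as follows. Section~2 reduces the problem to normal forms. Section~3 turns a commutative vector field into a linear equation, in the spirit of Poincar\'e's perturbation argument, and bounds the cokernels of differential operators. The bound adapts the counting behind Bernstein's inequality \cite{B72}; for other links between $\mathcal D$-modules and vector fields see \cite{BL88,ES12}. Section~4 studies the nonlinear monodromy of two model systems, following the idea of Ziglin \cite{Zi82} and its higher-order form in \cite{MRS07}. The main results are proved in Section~5, and Section~6 contains examples.

\section{Reduction to Normal Forms}

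We first check that our hypotheses pass to the normal form.

\begin{lem}
\label{lem:nf}
Let $2\le m<N\le\infty$, and let $\Fset$ be the algebraic closure of the field generated by the coefficients of $H$ of degree at most $m$. Suppose that the coefficients of degrees $m+1,\dots,N$ are algebraically independent over $\Fset$. Then $H$ has a normal form whose coefficients of degree at most $m$ lie in $\Fset$, and whose resonant coefficients of degrees $m+1,\dots,N$ are algebraically independent over $\Fset$.
\end{lem}

\begin{proof}
The linear change that diagonalizes the semisimple part can be taken over $\Fset$, and it preserves the hypothesis. At the step of degree $d$, the usual normalization inverts $X_{H_2}$ on the span of the nonresonant monomials of degree $d$, and does not alter the resonant terms of that degree. Hence each resonant coefficient of degree $d$ in the normal form is the corresponding coefficient of $H_d$ plus a polynomial over $\Fset$ in coefficients of lower degree. The claim follows by induction on $d$.
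\end{proof}

From now on $H=S+G$ is in normal form, and we write
\[
X=X_G,\qquad Z_i=X_{J_i}.
\]
The linear part of $X$ is nilpotent, and $X_S$ is a constant linear combination of the $Z_i$. The $Z_i$ generate a torus $T\cong(\Cset^*)^\ell$ of diagonal matrices, whose invariant monomials are the resonant ones. The eigenspaces $R_\mu=\ker(X_S-\mu)$ are exactly the joint eigenspaces of the $Z_i$, and we call $\mu$ the \emph{weight}. For $k\in\Lambda$ let $z^k=x^{k^+}y^{k^-}$, where $k^\pm$ are the positive and negative parts of $k$. The resonant monomials are the $I^az^k$ with $a\in\Zset_{\ge0}^n$ and $k\in\Lambda$.

The next lemma is essentially due to Walcher \cite{W00} and Zung \cite{Z25}.

\begin{lem}
\label{lem:inv}
Let $Y$ be a vector field with coefficients in $K$ that commutes with $X_H$. Then $Y=\hat Y/b$, where $b\in R_\mu$ for some $\mu$, the field $\hat Y$ has coefficients in $R$, and
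\begin{equation}
[X_S,\hat Y]=\mu\hat Y,\qquad Xb=\kappa b,\qquad[X,\hat Y]=\kappa\hat Y
\label{eqn:semi}
\end{equation}
with $\kappa\in R_0\cap\m$. In particular, $Y$ is $T$-invariant and commutes with $X$.
\end{lem}

\begin{proof}
Let $\mathfrak b$ be the ideal of those $b\in R$ for which $bY$ has coefficients in $R$. It is principal because $R$ is factorial, and it is stable under $X_H$ because $[X_H,bY]=(X_Hb)Y$. On each $R/\m^d$ the semisimple part of $X_H$ is $X_S$. Since ideals are closed, $\mathfrak b$ contains the weight components of its elements. Some component $b\in R_\mu$ of a generator lies outside $\m\mathfrak b$, and so is a generator.

Then $Xb=\kappa b$ with $\kappa\in R_0$, and $\kappa(0)=0$ because the linear part of $X$ is nilpotent. For $\hat Y=bY$ we have
\[
(\ad X_S-\mu)\hat Y+(\ad X-\kappa)\hat Y=0.
\]
The two operators commute. Modulo $\m^d$, the first is semisimple and the second is nilpotent. Hence each of them annihilates $\hat Y$.
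\end{proof}

A derivation of the field $\Cset$ acts on $R$ coefficientwise and commutes with the $\partial/\partial z_j$. In characteristic zero, derivations extend to every field extension. So by Lemma~\ref{lem:nf} the hypothesis of Theorem~\ref{thm:main1} gives a normal form with the following property:
\begin{enumerate}
\item[(D)] For every resonant monomial $g$ of degree greater than $m$ there is a derivation $\partial_g$ of $\Cset$ such that $\partial_gG=g$.
\end{enumerate}

For a prime ideal $\q\subset R$, let $r(\q)$ be the rank of $Z_1,\dots,Z_\ell,X$ over the fraction field of $R/\q$.

\begin{lem}
\label{lem:rank}
If $q\ge2$ and {\rm(D)} holds, then $r(0)=\ell+1$, and $\hgt\q+r(\q)\ge\ell+2$ for every prime $\q\ne0$.
\end{lem}

\begin{proof}
Let $a$ be the number of indices $j$ with $x_j,y_j\in\q$. Then $\hgt\q\ge2a$, and $Z_1,\dots,Z_\ell$ have rank at least $\ell-a$ modulo $\q$. This gives the inequality unless $\hgt\q\le1$ or $\q=(x_j,y_j)$. In these cases it suffices to show that $X$ is not in the span of the $Z_i$ modulo $\q$, and for this we find a resonant monomial $F$ with $XF\notin\q$.

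Suppose that $\q\subset(x_j,y_j)$ for some $j$. Since $q\ge2$, there is $k\in\Lambda$ with $k_j=0$ and $k_i\ne0$ for some $i$. For large $M$ the coefficient of $I_i^Mz^k$ in $G$ is nonzero by (D). Hence this monomial occurs in $XI_i$, and $XI_i\notin(x_j,y_j)$.

It remains to consider $\q=(f)$, where $f$ is irreducible and divides no monomial. Take $k\in\Lambda$ with $k_i\neq0$, and let $F_1=I_i$ and $F_2=z^k$. Suppose that $XF_s=fA_s$ for $s=1,2$. Applying $\partial_g$ gives
\[
X_gF_s\equiv(\partial_gf)A_s\pmod f.
\]
So $f$ divides $\det(X_{g_r}F_s)_{r,s=1,2}$ for all resonant monomials $g_1,g_2$ of degree greater than $m$. For $g_r=F_r^M$ this determinant is $M^2k_i^2(F_1F_2)^{M-1}F_2^2$, which is a contradiction.
\end{proof}

Let $\mathfrak s(G)$ be the ideal generated by the minors of order $\ell+1$ of $(Z_1,\dots,Z_\ell,X)$. Under the hypotheses of Lemma~\ref{lem:rank} its height is at least two. We end this section with a standard argument; compare \cite{MT76}.

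\begin{lem}
\label{lem:ring}
If $\hgt\mathfrak s(G)\ge2$, then condition {\rm(i)} of Definition~$\ref{dfn:max}$ implies condition {\rm(ii)}.
\end{lem}

\begin{proof}
Let $f=(J_1,\dots,J_\ell,H)$, and let $F\in R$ be a first integral. By (i), $\d F=\sum a_i\,\d f_i$ with unique $a_i\in K$. The maximal minors of $\D f$ have no common factor, so $a_i\in R$ by Cramer's rule. Taking the Lie derivative along $X_H$ shows that the $a_i$ are first integrals. Thus $\D_iF=a_i$ defines derivations of the ring of first integrals, and they commute because $\d^2F=0$.

Let $\mathcal N$ be the set of first integrals $F$ with $(\D^\beta F)(0)=0$ for all multi-indices $\beta$. It lies in $\m$ and is stable under the $\D_i$. If $\mathcal N\subset\m^d$, then the differentials of its elements have coefficients in $\m^d$, so $\mathcal N\subset\m^{d+1}$. Hence $\mathcal N=0$. For any first integral $F$, the difference $F-\sum_\beta(\D^\beta F)(0)f^\beta/\beta!$ lies in $\mathcal N$.
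\end{proof}

\section{Cokernels of Differential Operators}

We first derive a scalar linear equation from a commutative vector field.

\begin{prop}
\label{prop:lin}
Assume {\rm(D)}, and let $Y=\hat Y/b\neq0$ be as in Lemma~$\ref{lem:inv}$. Define differential operators on $R$ by
\[
L=X-2\kappa,\qquad Pg=\omega([\hat Y,X_g],\hat Y).
\]
Then $P$ has order two and principal symbol $\pm\langle\zeta,\hat Y\rangle^2$, and it raises weights by $2\mu$. Moreover, $Pg\in LR_{2\mu}$ for every resonant monomial $g$ of degree greater than $m$.
\end{prop}

\begin{proof}
The second-order part of $Pg$ is $\pm\D^2g(\hat Y,\hat Y)$, and $\hat Y$ has weight $\mu$. This gives the first assertions. Let a prime denote $\partial_g$. From \eqref{eqn:semi} we get
\[
[X_g,\hat Y]+[X,\hat Y']=\kappa'\hat Y+\kappa\hat Y'.
\]
Only monomials of $\hat Y$ occur in $\hat Y'$, so $\psi=\omega(\hat Y',\hat Y)$ lies in $R_{2\mu}$. Since $X$ preserves $\omega$,
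\[
X\psi=\omega([X,\hat Y'],\hat Y)+\omega(\hat Y',[X,\hat Y])=Pg+2\kappa\psi.
\]
Hence $Pg=L\psi$.
\end{proof}

So adding the image of $P$ hardly reduces the cokernel of $L$. The next result says that an operator with an independent symbol must reduce it substantially.

\begin{prop}
\label{prop:dim}
Let $P_1,\dots,P_r$ be differential operators with coefficients in $R$. Suppose that their principal symbols $\sigma_1,\dots,\sigma_r$ generate an ideal of height at least $e$ in $R[\zeta_1,\dots,\zeta_{2n}]$. Then
\[
\dim_\Cset R/(P_1R+\dots+P_rR+\m^d)=O(d^{2n-e})\quad\text{as }d\to\infty.
\]
\end{prop}

\begin{proof}
Denote the quotient by $V$. Let $E$ be the space of polynomials of degree less than $d$, and let $\mathcal D$ be the space of differential operators of order less than $d$ with coefficients in $R$. The restriction map $\mathcal D\to\operatorname{Hom}_\Cset(E,V)$ is surjective. Indeed, the values of $\sum a_\alpha\partial^\alpha$ on the monomials $z^\beta$ can be prescribed by choosing the $a_\beta$ in order of increasing $|\beta|$.

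The kernel of this map contains $\m^d\mathcal D$ and all products $P_iQ$ of order less than $d$. Filter $\mathcal D$ by order. The principal symbols of the kernel then include all elements of the ideal $(\sigma_1,\dots,\sigma_r)+\m^dR[\zeta]$ that are homogeneous in $\zeta$ of degree less than $d$. With $\mathfrak n=(z,\zeta)$, we obtain
\begin{align*}
\dim E\cdot\dim V
&\le\dim R[\zeta]/\bigl((\sigma_1,\dots,\sigma_r)+(z)^d+(\zeta)^d\bigr)\\
&\le\dim R[\zeta]/\bigl((\sigma_1,\dots,\sigma_r)+\mathfrak n^{2d}\bigr).
\end{align*}
The last quantity is a Hilbert--Samuel function of a local ring of dimension at most $4n-e$, so it is $O(d^{4n-e})$. Since $\dim E\ge d^{2n}/(2n)!$, the result follows.
\end{proof}

\section{Monodromy of Two Model Systems}

Everything in this section depends only on the lattice $\Lambda$, of rank $q\ge2$. Let $\M$ be the set of resonant monomials of degree at least three, and let $|k|=\sum|k_j|$.

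\subsection{The models}

We allow permutations of the indices and the substitutions $(x_j,y_j)\mapsto(y_j,-x_j)$. With these, any given nonzero $k\in\Lambda$ can be made to satisfy $k_1>0$ and $k_j\ge0$ for all $j$.

\begin{lem}
\label{lem:model}
There are such a vector $k\in\Lambda$ and positive integer degrees $v(x_j),v(y_j)$, with $v(x_j)+v(y_j)$ independent of $j$, such that both monomials of one of the polynomials
\[
\text{\rm(A)}\quad G_*=x^k+y^k\ \text{ with }|k|=3,\qquad
\text{\rm(B)}\quad G_*=I_1^2+x^k
\]
belong to $\M$ and have the least $v$-degree $v_0$ in $\M$.
\end{lem}

\begin{proof}
If $\Lambda$ contains a vector with $|k|=3$, take (A) with the usual degree. Otherwise it contains none with $|k|=1$ either, and $\M$ has no cubic element. If in addition $\Lambda$ contains a vector with $|k|=4$, take (B) with the usual degree.

In the remaining case $|k|\ge5$ on $\Lambda\setminus\{0\}$. Choose $k^0\in\Lambda\setminus\{0\}$, and for $0\le t<1$ let
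\[
v(x_j)=1-t\operatorname{sgn}k^0_j,\qquad v(y_j)=1+t\operatorname{sgn}k^0_j.
\]
Then $v(z^k)\ge(1-t)|k|$, with equality for $k=k^0$. So $\min_{k\ne0}v(z^k)$ is continuous and piecewise linear in $t$, is at least $5$ at $t=0$, and tends to $0$ as $t\to1$. It equals $4=v(I_1^2)$ at some rational $t$, and for this $t$ every element of $\M$ has degree at least $4$. Take (B) with a minimizing $k$, and clear denominators in $v$.
\end{proof}

Let $X_*=X_{G_*}$. In case (A), define a curve $C\subset\Cset^{2n}$ by
\[
(x_j,y_j)=\sqrt{k_j}\,(u_1,u_2)\ \text{ if }k_j>0,\qquad
x_j=y_j=1\ \text{ if }k_j=0,\qquad u_1^3+u_2^3=1.
\]
It is invariant under $X_*$, which acts by $\dot u_1=\gamma u_2^2$ and $\dot u_2=-\gamma u_1^2$, where $\gamma=\prod_{k_j>0}k_j^{k_j/2}$. In case (B), define $C$ by
\[
(x_1,y_1)=(u,s/u),\qquad(x_j,y_j)=(1,\sqrt2+k_js/k_1)\ \text{ for }j\ge2,\qquad s^2+u^{k_1}=1,
\]
with $u\ne0$. It is invariant too, with $\dot u=2su$ and $\dot s=-k_1u^{k_1}$. In both cases $C$ is a smooth irreducible affine curve on which none of $x_j$, $y_j$, $X_*I_1$ vanishes identically.

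Let $\mathcal A$ be the algebra of restrictions to $C$ of resonant polynomials, and let $\tilde C$ be the normalization of $\operatorname{Spec}\mathcal A$.

\begin{lem}
\label{lem:betti}
The map $C\to\tilde C$ is finite, and the first Betti number of $\tilde C$ is at least two.
\end{lem}

\begin{proof}
In case (A), $\mathcal A$ contains $s=u_1u_2$ and $a=u_1^3$. They generate the coordinate ring of the once-punctured elliptic curve $E=\{s^3=a(1-a)\}$. In case (B), $\mathcal A$ contains $I_1=s$ and $y^k=\pi(s)/(1-s^2)$, where $\pi$ is a polynomial with $\pi(\pm1)\ne0$. They generate the coordinate ring of $E=\Cset\setminus\{\pm1\}$. In both cases $C\to E$ is finite and factors through $\tilde C$, and $b_1(E)=2$. A finite map of smooth connected curves is surjective on rational homology.
\end{proof}

Fix a nonzero regular function $f_0$ on $\tilde C$ with $f_0\Cset[\tilde C]\subset\mathcal A$. Remove from $\tilde C$ the zeros of $f_0$, the branch points of $C\to\tilde C$, and the images of the zeros of $x_j$, $y_j$ and $X_*I_1$. In what remains, choose simple piecewise smooth loops $\gamma_1,\gamma_2$ that meet only at their base point and are independent in $H_1(\tilde C;\Qset)$. Then $\tilde C\setminus(\gamma_1\cup\gamma_2)$ has no relatively compact component.

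By Bishop's theorem \cite{Bi58}, if a compact subset of an open Riemann surface has empty interior and its complement has no relatively compact component, then every continuous function on it is a uniform limit of functions holomorphic on the surface. On an affine curve, holomorphic functions are locally uniform limits of regular ones. Since $f_0$ has no zero on the loops, we conclude that
\begin{equation}
\mathcal A\ \text{ is dense in the continuous functions on }\gamma_1\cup\gamma_2.
\label{eqn:dense}
\end{equation}

\subsection{The monodromy maps}

Lift $\gamma_1,\gamma_2$ to paths in $C$ that start at one point $z_0$. They are traced by the solution $z(t)$ of $\dot z=X_*(z)$, $z(0)=z_0$, as $t$ runs along paths $\Gamma_1,\Gamma_2$ in the complex plane. Resonant polynomials separate the $T$-orbits in $(\Cset^*)^{2n}$ and provide local coordinates on their space, because a $T$-invariant Laurent monomial is a resonant monomial divided by a power of $I_1\cdots I_n$. Hence some $\tau_i\in T$ sends the end point of the $i$th lift to $z_0$.

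Consider the universal deformation
\[
G_c=G_*+\sum_{g\in\M}c_gg .
\]
Put $w=z-z_0$, and let $\O=\Cset[[c,w]]$ be the inverse limit of the power series rings in $w$ and finitely many $c_g$. Solving the variational equations of all orders, we obtain the flow $\Phi_c^t$ of $X_{G_c}$ as a formal series in $(c,w)$ whose coefficients are holomorphic in $t$ along $\Gamma_i$. Let $M_i$ be the flow along $\Gamma_i$ followed by $\tau_i$. It defines an automorphism of $\O$ that preserves $c$, $\omega$, $J_1,\dots,J_\ell$ and $G_c$.

For $c=0$ the map $M_i$ fixes $z_0$, and it preserves $G_*$ and the functions $\sum\rho_jI_j$ with $\rho\cdot k=0$. These provide $n$ functions in involution, which are independent at $z_0$ because $X_*I_1(z_0)\ne0$. The symplectic matrix $\D M_i(z_0)$ is therefore the identity on a Lagrangian subspace and on the quotient by it, so it is unipotent. It follows that $M_i$ acts unipotently on every finite-order truncation of $\O$. Thus
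\[
\xi_i=\log M_i
\]
is a formal vector field in $w$ with coefficients in $\O$, and each coefficient of $M_i^t=\exp(t\xi_i)$ is a polynomial in $t$. By interpolation from $t\in\Nset$, the field $\xi_i$ preserves $\omega$, $J_1,\dots,J_\ell$ and $G_c$.

By the Carath\'eodory--Jacobi--Lie theorem there are symplectic coordinates $(\varphi,p)$ centered at $z_0$, with $X_{p_j}=\partial/\partial\varphi_j$, in which $p_1,\dots,p_{\ell+1}$ equal $J_1,\dots,J_\ell,G_*$ up to constants. We remove the terms of $G_c-G_*$ order by order in $c$, using the time-one maps of their primitives $\mp\int_0^{\varphi_{\ell+1}}(\cdot)\,\d\varphi_{\ell+1}$. These maps preserve the $J_i$. We obtain \emph{adapted coordinates} in $\O$, still denoted by $(\varphi,p)$, in which $p_1,\dots,p_{\ell+1}$ equal $J_1,\dots,J_\ell,G_c$ up to constants.

In adapted coordinates $\xi_i=X_{h_i}$, where $h_i$ is a formal series in $c$ and
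\[
\eta=(p_1,\dots,p_n,\varphi_{\ell+2},\dots,\varphi_n)
\]
that vanishes at $\eta=0$. Since $q\ge2$, the variable $\varphi_n$ occurs in $\eta$. Let $f_1,\dots,f_e$ be the monomials of degrees one and two in $\eta$, and set
\[
h^{(a)}=X_{h_1}^{3a}h_2,\quad\text{so that}\quad X_{h^{(a)}}=(\ad\xi_1)^{3a}\xi_2,\qquad a=1,\dots,e.
\]
Let $\Delta\in\O$ be the determinant of the $e\times e$ matrix of all first and second partial derivatives of $h^{(1)},\dots,h^{(e)}$ with respect to $\eta$.

\begin{prop}
\label{prop:delta}
$\Delta\ne0$.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $r=3e+2$. The value of $\Delta$ at $\eta=0$ is a universal polynomial in the $r$-jets of $h_1$ and $h_2$, taken without constant terms. This polynomial is not zero. Indeed, for the pair $h_1=p_n$, $h_2=\sum_a\varphi_n^{3a}f_a$, the $2$-jet of $h^{(a)}=\partial_{\varphi_n}^{3a}h_2$ is a nonzero multiple of $f_a$. A formal submersion pulls back a nonzero polynomial to a nonzero series. So it suffices to prove that the map from $c$ to the pair of $r$-jets has a surjective differential at $c=0$.

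\emph{Step 2.} We differentiate in the direction $G_*+\theta g$, where $g\in\operatorname{span}\M$ vanishes at $z_0$ to order greater than $r+1$. Let the superscript $0$ refer to $c=0$. Variation of constants gives
\[
M_i=M_i^0\circ\exp(\theta X_{g_i})+O(\theta^2),\qquad
g_i=\int_{\Gamma_i}g\circ\Phi_0^t\,\d t.
\]
The function $g_i$ is $T$-invariant and $X_*g_i=g\circ M_i^0-g$, so its $r$-jet depends only on $\eta$. The first variation of the adapted coordinates is generated by a function of order greater than $r+2$, and it does not affect the $r$-jet of $\dot h_i=\partial_\theta h_i|_{\theta=0}$. The formula for the derivative of the exponential map now gives
\[
g_i\equiv\sum_{j\ge0}\frac{1}{(j+1)!}X_{h_i^0}^{\,j}\,\dot h_i
\]
modulo constants and terms of order greater than $r$. The field $X_{h_i^0}$ vanishes at $z_0$ and has a nilpotent linear part, so the operator on the right is invertible on $r$-jets. It remains to show that the $r$-jets of $g_1$ and $g_2$ can be prescribed independently, modulo constants.

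\emph{Step 3.} Let $\mathfrak a$ be the ideal of resonant polynomials that vanish on $C$, and let $1\le s\le r$. For $g\in\mathfrak a^s$, the function $g\circ\Phi^t_0$ vanishes at $z_0$ to order at least $s$. Its homogeneous part $g^{[s]}(t)$ of degree $s$ is a polynomial in $\eta$, since along $C$ the differentials of elements of $\mathfrak a$ annihilate $X_*$ and the $Z_i$.

Fix an interior point $t_*$ of $\Gamma_1$ and a homogeneous polynomial $f(\eta)$ of degree $s$. The curve $\operatorname{Spec}\mathcal A$ is smooth at the image of $z(t_*)$. Hence the differentials of the elements of $\mathfrak a$ at $z(t_*)$ span all covectors that annihilate $X_*$ and the $Z_i$. So there is $g\in\mathfrak a^s$ with $g^{[s]}(t_*)=f$. Choose a resonant polynomial $F$ that vanishes at $z_0$ but not at $z(t_*)$. After multiplying $g$ by a constant multiple of $I_1^2F^{r+2}$, we may assume that $g$ also satisfies the requirements of Step~2.

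For any resonant polynomial $\psi$, the functions $(\psi g)_i$ have order at least $s$, and their parts of degree $s$ are
\[
\int_{\Gamma_i}\psi(z(t))\,g^{[s]}(t)\,\d t,\qquad i=1,2.
\]
By \eqref{eqn:dense}, $\psi$ can approximate a bump function on $\gamma_1\cup\gamma_2$ that is concentrated near the image of $z(t_*)$ and has integral one with respect to $\d t$. So $(f,0)$ lies in the closure of the space of these pairs. The space is linear and finite-dimensional, so it contains $(f,0)$. The same argument on $\Gamma_2$ yields $(0,f)$. Treating $s=1,\dots,r$ in turn completes the proof.
\end{proof}

\section{Proofs of the Main Theorems}

\subsection{Proof of Theorem~\ref{thm:main1}}

We may assume that $H$ is in normal form and satisfies (D). By Lemmas~\ref{lem:rank} and \ref{lem:ring}, it suffices to prove condition (i) of Definition~\ref{dfn:max}. Suppose that $Y=\hat Y/b$ commutes with $X_H$ and is not in the span of $Z_1,\dots,Z_\ell,X$. Let $\mu$, $L$ and $P$ be as in Lemma~\ref{lem:inv} and Proposition~\ref{prop:lin}, and let $\mu_i$ be the eigenvalue of $Z_i$ on $R_\mu$.

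We apply Proposition~\ref{prop:dim} to the operators
\[
Z_1-2\mu_1,\ \dots,\ Z_\ell-2\mu_\ell,\ L,\ P.
\]
A prime $\mathfrak p\subset R[\zeta]$ that contains their symbols contains the linear forms $\langle\zeta,Z_i\rangle$, $\langle\zeta,X\rangle$ and $\langle\zeta,\hat Y\rangle$. Let $\q=\mathfrak p\cap R$. Then $\hgt\mathfrak p$ is at least $\hgt\q$ plus the rank of these forms modulo $\q$. This sum is at least $\ell+2$, by the choice of $Y$ if $\q=0$ and by Lemma~\ref{lem:rank} otherwise. We have $2n-\ell-2=n+q-2$. Projecting onto the weight $2\mu$, we obtain
\[
\dim R_{2\mu}/\bigl(LR_{2\mu}+PR_0+R_{2\mu}\cap\m^d\bigr)=O(d^{n+q-2}).
\]
By Proposition~\ref{prop:lin}, modulo $LR_{2\mu}+\m^d$ the space $PR_0$ is spanned by the images of the finitely many resonant monomials of degree at most $m$. Hence
\begin{equation}
\dim R_{2\mu}/\bigl(LR_{2\mu}+R_{2\mu}\cap\m^d\bigr)=O(d^{n+q-2}).
\label{eqn:upper}
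\end{equation}

We now show that the cokernel of $L$ is larger than this. Choose linear coordinates $u_1,\dots,u_{2n}$ that are eigenvectors of $X_S$, such that the linear part of $X$ sends $u_i$ into the span of the $u_j$ with $j>i$. Give $u_i$ the degree $2n+i$, and let $\f_d$ be the ideal of series whose order for this grading is at least $d$. Every nonlinear monomial has degree greater than $4n$, and $\kappa\in\m$. Therefore
\[
L\f_d\subset\f_{d+1},\qquad\m^d\subset\f_d\subset\m^{\lceil d/4n\rceil}.
\]
Let $W_d=R_{2\mu}/(R_{2\mu}\cap\f_d)$. The operator $L$ induces a map $W_d\to W_{d+1}$, whose cokernel has dimension at least $\dim W_{d+1}-\dim W_d$. By \eqref{eqn:upper} this difference is $O(d^{n+q-2})$, so
\[
\dim W_d=O(d^{n+q-1}).
\]
On the other hand, $R_{2\mu}$ contains a monomial of $b^2$ together with its products with all $I^az^k$, $a\in\Zset^n_{\ge0}$, $k\in\Lambda$. So $\dim W_d$ is at least a positive constant times $d^{n+q}$ for large $d$. This contradiction proves the theorem.\qed

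\subsection{Proof of Theorem~\ref{thm:main2}}

By Lemma~\ref{lem:nf}, condition (a) implies (b). So let $H=S+G$ be a normal form that satisfies (b), with $N$ to be chosen. We use the notation of Section~4 and write $G=G_*+\sum_{g\in\M}c_g^0g$. The $c^0_g$ with $\deg g\le N$ are algebraically independent over $\Qset$.

\emph{Step 1: choice of $N$.} Give $c_g$ the degree $v(g)-v_0\ge0$, and give $w$ the degree zero. Only finitely many $c_g$ have any given degree. By Proposition~\ref{prop:delta}, $\Delta$ has a nonzero homogeneous part $\Delta_0$ of least degree $j_0$. Take $N$ so large that $\deg g\le N$ whenever $v(g)\le v_0+j_0$. Then $\Delta_0$ involves only the $c_g$ with $\deg g\le N$. Choose complex numbers $a_g$, $\deg g\le N$, algebraically independent over $\Qset$, such that
\[
\Delta_0(\delta a,w)\ne0\quad\text{in }\Cset[[\delta,w]].
\]
This is possible because some coefficient of this series is a nonzero polynomial in $a$.

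\emph{Step 2: degeneration to the model.} Let $Y=\hat Y/b$ be as in Lemma~\ref{lem:inv}. The coefficients of $G$, $\hat Y$ and $b$ generate a countable field. The Puiseux field $\Omega=\bigcup_r\Cset((\delta^{1/r}))$ is algebraically closed and has uncountable transcendence degree over $\Qset$. So there is an embedding $\sigma$ of the former field in $\Omega$ with $\sigma(c^0_g)=\delta a_g$ for $\deg g\le N$.

Apply $\sigma$ to all coefficients, and then substitute $z_j\mapsto\epsilon^{v(z_j)}z_j$. This multiplies $\omega$ by a power of $\epsilon$, leaves the $Z_i$ unchanged, and turns $X$ into a power of $\epsilon$ times $X_{G_c}$, where
\begin{equation}
c_g=\epsilon^{v(g)-v_0}\sigma(c_g^0).
\label{eqn:spec}
\end{equation}
After multiplication by powers of $\epsilon$, the transforms of $\hat Y$ and $b$ have coefficients in $\Omega[z][[\epsilon]]$. We keep the same letters for them. The field $Y=\hat Y/b$ is $T$-invariant and commutes with $X_{G_c}$.

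With $z=z_0+w$, the ring $\Omega[z][[\epsilon]]$ is contained in the domain
\[
B=\Bigl(\bigcup_r\Cset[[\delta^{1/r},w]][\delta^{-1}]\Bigr)[[\epsilon]].
\]
The substitution \eqref{eqn:spec} defines a homomorphism $\O\to B$ that commutes with $\partial/\partial w$. Indeed, the $c_g$ of degree zero become $\delta a_g$, and only finitely many monomials in the other $c_g$ contribute to each power of $\epsilon$. The image of $\Delta$ is
\begin{equation}
\epsilon^{j_0}\Delta_0(\delta a,w)+O(\epsilon^{j_0+1})\ne0,
\label{eqn:nonzero}
\end{equation}
regardless of the terms of $G$ of degree greater than $N$.

\emph{Step 3: $Y$ commutes with $\xi_1$ and $\xi_2$.} For a map $\Psi$ with components in $B$, consider the identity
\begin{equation}
b\cdot(\hat Y\circ\Psi)=(b\circ\Psi)\cdot\D\Psi\,\hat Y,
\label{eqn:inv}
\end{equation}
which says that $\Psi$ preserves $Y$. The compositions make sense because $\hat Y$ and $b$ are polynomial in $z$ at each order in $\epsilon$. Since $[X_{G_c},Y]=0$, the identity holds for $\Psi=\Phi_c^t$ as a power series in $t$. The coefficient of each monomial in $(\epsilon,\delta,w)$ on either side is holomorphic in $t$, so the identity persists under continuation of $z(t)$ along any path.

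For $j\in\Nset$, the map $M_i^j$ is the flow along $j$ successive translates of $\Gamma_i$, followed by $\tau_i^j$. As $\hat Y$ and $b$ have the same $T$-weight, \eqref{eqn:inv} holds for $\Psi=M_i^j$. For $\Psi=M_i^t$, every coefficient in \eqref{eqn:inv} is a polynomial in $t$, so the identity holds for all $t$. Differentiating at $t=0$ gives $[\xi_i,Y]=0$ over the fraction field of $B$.

\emph{Step 4: condition {\rm(i)}.} It follows that $Y$ commutes with $X_h$ for $h=h^{(1)},\dots,h^{(e)}$. Applying $[X_h,Y]=0$ to the adapted coordinate $p_n$ gives
\[
X_h(Yp_n)+\sum_j(Y\eta_j)\frac{\partial^2h}{\partial\eta_j\partial\varphi_n}=0.
\]
This is a linear relation among the first and second derivatives of $h$, with coefficients independent of $h$, and its first term involves only first derivatives. By \eqref{eqn:nonzero} all its coefficients vanish. So $Y\eta_j=0$ for all $j$, and $Y$ is a combination of $\partial/\partial\varphi_1,\dots,\partial/\partial\varphi_{\ell+1}$, that is, of $Z_1,\dots,Z_\ell,X_{G_c}$.

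The embedding $\sigma$ and the rescaling are injective. Hence
\[
Y\wedge Z_1\wedge\dots\wedge Z_\ell\wedge X=0
\]
for the original vector fields. The monomial $x^k$ occurs in $G$, so $XI_1\ne0$, and $Z_1,\dots,Z_\ell,X$ are independent. This proves (i).

\emph{Step 5: condition {\rm(ii)}.} Fix a series $G^1=\sum_{g\in\M}c^1_gg$ all of whose coefficients are algebraically independent over $\Qset$. By Lemma~\ref{lem:rank}, $\hgt\mathfrak s(G^1)\ge2$. So $\mathfrak s(G^1)$ and suitable $2n-2$ linear forms generate an ideal that contains some $\m^d$. By Nakayama's lemma the same is true of $\mathfrak s(G)$ whenever $G\equiv G^1\bmod\m^{d+2}$, and then $\hgt\mathfrak s(G)\ge2$.

Enlarge $N$ so that $N\ge d+1$. Under (b), an automorphism of the field $\Cset$ carries the $N$-jet of $G$ to that of $G^1$. Such an automorphism preserves heights, so $\hgt\mathfrak s(G)\ge2$, and Lemma~\ref{lem:ring} gives (ii). All choices that entered $N$ depend only on $\Lambda$.\qed

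\subsection{Proof of Corollary~\ref{cor:fam}}

For a Hamiltonian $H$, let $d_N$ be the number of its coefficients of degrees $2,\dots,N$ minus their transcendence degree over $\Qset$. The sequence $d_N$ is nondecreasing, and the independence hypothesis of Theorem~\ref{thm:main1} says that it is eventually constant. If the hypothesis fails, then for some $N$ the coefficients of degrees $m+1,\dots,N$ lie in an algebraic set $\Sigma$ that is defined over $\Qset$ and has codimension greater than $s$.

Fix $N$ and $\Sigma$. The vectors $(a_\alpha)_{m<|\alpha|\le N}$ for which this happens to some $H^\nu+A$ form the image of $\Sigma(\Rset)\times\Rset^s$ under a $C^1$ map. The source is a finite union of manifolds of lower dimension than the target, so the image has measure zero. There are only countably many pairs $(N,\Sigma)$.\qed

\section{Examples}

\subsection{Oscillators with commensurable frequencies}

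Let $n\ge3$ and
\[
H_2=\tfrac12\sum_{j=1}^n\omega_j(x_j^2+y_j^2),
\]
where the $\omega_j$ are nonzero integers of any signs. Then $q=n-1$, and there is a single Gustavson integral $J=H_2+\cdots$. Theorem~\ref{thm:main2} gives the following.

\begin{prop}
There is an integer $N$ such that, for almost all real $H_3,\dots,H_N$ and all terms of higher degree, the formal first integrals of $H$ are exactly the power series in $J$ and $H$. In particular, $H$ is not meromorphically integrable in the Bogoyavlenskij sense near the origin.
\end{prop}

By condition (b), the conclusion also holds for almost every normal form truncated at degree $N$. This covers the $1{:}2{:}2$ resonance, whose cubic normal form is always integrable (see \cite{C18}). It also covers resonances of arbitrarily high order, whose normal forms depend only on the actions up to arbitrarily high degree.

\subsection{Explicit Hamiltonians at degenerate equilibria}

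Let $H^0\in\m^2$ be any polynomial of degree at most $m$ with real algebraic coefficients and resonance degree $q\ge2$. For instance, its quadratic part may be nilpotent with $n\ge2$, or may have the eigenvalues $0,0,\pm i,\pm i$ with any Jordan structure. Assign distinct primes $p_\alpha$ to the multi-indices $\alpha$ with $|\alpha|>m$, and let
\begin{equation}
H=H^0+\sum_{|\alpha|>m}e^{-\sqrt{p_\alpha}}z^\alpha.
\label{eqn:ex}
\end{equation}
The series converges in the unit polydisc. The numbers $\sqrt{p_\alpha}$ are linearly independent over $\Qset$. By the Lindemann--Weierstrass theorem, the numbers $e^{-\sqrt{p_\alpha}}$ are therefore algebraically independent over $\overline\Qset$, and Theorem~\ref{thm:main1} applies.

\begin{prop}
The real-analytic Hamiltonian \eqref{eqn:ex} is maximally nonintegrable. If $H^0_2$ is nilpotent, its only formal first integrals are the power series in $H$.
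\end{prop}

\end{document}
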